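\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Invariant Gibbs measures for Schr\"odinger maps]{Invariant Gibbs measures for one-dimensional Schr\"odinger maps into compact K\"ahler manifolds}
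\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the Schr\"odinger maps equation, on the line and on the circle, whose law at every time is the Gibbs measure. The target is an arbitrary compact K\"ahler manifold, the temperature is arbitrary, and an external potential is allowed. The data are Brownian paths. For a target without symmetries the equation contains the square of a white noise, which has no meaning at a fixed time. We prove that it converges after integration in time, with no infinite renormalization.

The main tool is a normal form, carried out on all scales, for a spin chain built from the heat kernel of the target. It uses neither integrability nor symmetry. The solutions are obtained by compactness, and we do not prove that they are unique.
\end{abstract}

\maketitle

\section{Introduction}

Does the one-dimensional Schr\"odinger maps equation
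\begin{equation}\label{SM}
\partial_t u=J\bigl(\nabla_x\partial_x u-\nabla V(u)\bigr),\qquad u:\R_t\times\X\to M,
\end{equation}
have solutions in thermal equilibrium? Here $M$ is a compact connected K\"ahler manifold with complex structure $J$, the potential $V$ is smooth, and $\X$ is $\R$ or $\R/L\Z$.

When $M=\mathbb S^2$ and $V=0$, this is the continuum Heisenberg model, and the question is the one with which Angelopoulos, Killip, and Visan open \cite{AKV}. They settled its analogue for an integrable spin chain and left the continuum problem open. We give an affirmative answer for every $M$ and every $V$.

The energy for \eqref{SM} is $\int\frac12|\partial_xu|^2+V(u)\,dx$, so the Gibbs measure is a weighted Wiener measure. If the energy is discretized along geodesic polygons, with Riemannian (equivalently, symplectic) volume at each vertex, then the scalar curvature enters the weight in the limit. This was proved by Andersson and Driver \cite{AD}, and it leads to the following definition.

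\begin{definition}[Gibbs measure]
Given $\beta>0$, let $U=\beta V+\frac1{6\beta}\Scal$. On the circle, $\mu_\beta$ is the Brownian loop measure with generator $\frac1{2\beta}\Delta_M$, weighted by $\exp\{-\int U(u)\,dx\}$ and normalized. On the line, $\mu_\beta$ is the limit of these measures as $L\to\infty$, namely, the law of the stationary ground state diffusion of $-\frac1{2\beta}\Delta_M+U$.
\end{definition}

Samples of $\mu_\beta$ do not belong to $H^{1/2}_{\rm loc}$, the scaling-critical Sobolev space. The deterministic theory for general targets \cite{CSU,RRS,WZ} concerns data of finite energy or better; for the sphere, weak solutions in $H^{1/2}$ are studied in \cite{JS}. Statistically stationary solutions with values in the sphere were constructed in \cite{GH,GS}, but they have finite energy and are not Gibbs distributed.

The approach proposed in \cite{AKV}, and pursued in \cite{KOVW}, passes through the Hasimoto transform. This links the sphere to the focusing cubic NLS with white noise data. For the defocusing NLS on the circle, a strong solution with such data is obtained in the recent preprint \cite{Deya}, using coordinates of Birkhoff type. These works depend on complete integrability, which is not available for general $M$ or $V$. For wave maps with Brownian data, invariant measures were constructed by Brze\'zniak and Jendrej \cite{BJ} for spheres, starting from a discretization, and by Bringmann \cite{Bring} for Lie groups; see \cite{BLS} for the local theory with general targets. We know of no published construction of Gibbs dynamics for \eqref{SM} with a curved target.

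There is a standard compactness method for building stationary solutions of Hamiltonian PDE \cite{AC,BTT}. It applies when the nonlinearity is a well-defined random distribution at each fixed time. To see why this fails here, take $V=0$ and $F\in C^\infty(M)$. Smooth solutions obey
\begin{equation}\label{balance}
\partial_tF(u)=\partial_x\bigl[dF(J\partial_xu)\bigr]-S_F(\partial_xu,\partial_xu),
\end{equation}
where $S_F$ is the symmetric tensor with $S_F(v,v)=\nabla^2F(v,Jv)$. Along a Brownian path, the first term on the right is defined by stochastic integration. The second is absent exactly when $J\nabla F$ is a Killing field, as happens for the coordinate functions on the round sphere. A typical target has no nonconstant function of this kind. The second term is then the square of a white noise. If it is regularized at scale $\eps$ and paired with a test function, its \emph{variance} is of order $\eps^{-1}$, so subtracting its mean does not help. Any convergence must come from oscillation in time.

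Accordingly, we interpret the equation in spacetime. Let $\chi\in C_c^\infty(-\frac12,\frac12)$ be even with $\int\chi=1$. Put $k=\chi*\chi$, $k_\eps(s)=\eps^{-1}k(s/\eps)$, and
\[
\Delta_\eps u(x)=\int k_\eps''(s)\,\exp_{u(x)}^{-1}u(x+s)\,ds\in T_{u(x)}M .
\]
To make this globally defined, we fix a smooth symmetric function $\rho$ on $M\times M$ that equals $\frac12d^2$ near the diagonal, and read $\exp_p^{-1}p'$ as $-\nabla_p\rho(p,p')$. In flat space $\Delta_\eps u=\partial_x^2(k_\eps*u)$, and for smooth $u$ we always have $\Delta_\eps u\to\nabla_x\partial_xu$.

\begin{definition}[Weak solution]
For $\zeta\in C_c^\infty(\R\times\X)$ and $F\in C^\infty(M)$, let
\[
\cR_\eps(u;\zeta,F)=\iint \partial_t\zeta\,F(u)+\zeta\,dF\bigl(J(\Delta_\eps u-\nabla V(u))\bigr)\,dx\,dt .
\]
A continuous map $u:\R\times\X\to M$ is a \emph{weak solution} of \eqref{SM} if there is a sequence $\eps_n\to0$ along which $\cR_{\eps_n}(u;\zeta,F)\to0$ for all $\zeta$ and $F$.
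\end{definition}

Defining a nonlinearity through time integrals of its regularizations is in the spirit of the energy solutions of Gon\c calves and Jara \cite{GJ}. Their estimates come from the noise in the dynamics, and there is no noise in \eqref{SM}. We proceed in four steps:
\begin{itemize}
\item[(a)] find a spin chain whose Gibbs measure is a sampled Brownian motion;
\item[(b)] control the last term in \eqref{balance}, uniformly in the lattice spacing;
\item[(c)] identify the contribution of this term in terms of $\Delta_\eps u$;
\item[(d)] pass to the continuum limit.
\end{itemize}

Step (a) is taken in Section~\ref{S:chain}. The Gibbs measure in \cite{AKV} is a Markov chain, whose transition kernel is determined by the interaction. We reverse this and take the interaction to be the logarithm of the heat kernel.

Step (b), in Section~\ref{S:NF}, is the main one. Near a given point of $M$, we subtract from $F$ a cubic polynomial so that $S_F$ vanishes to second order there. The K\"ahler condition makes this possible. By \eqref{balance}, the polynomial contributes only total derivatives. At a finer scale the path has moved, so the subtraction must be repeated about new points. The errors are critical: they have the same size at every scale. To sum them, we use that the time derivative of \emph{any} local observable has conditional mean zero given the spins to its left. Errors from disjoint intervals are therefore martingale differences in $x$, and their cancellation closes an induction on scales. The argument draws on the normal form method \cite{Shatah}, on re-expansion about varying base points as in \cite{Hairer}, and on the practice in hydrodynamic limits of working modulo the range of the generator \cite[Chapters 7 and 11]{KL}.

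Step (c) is carried out in Section~\ref{S:id}, where the coefficient $\frac16$ emerges from the dynamics. Section~\ref{S:inv} contains step (d) and completes the proof of the following theorem. We regard $M$ as isometrically embedded in $\R^N$, and write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

\begin{theorem}[Invariance of the Gibbs measure]\label{T:main}
Let $M$ be a compact connected K\"ahler manifold, $V\in C^\infty(M)$, and $\beta>0$. There is a random continuous map $u:\R\times\X\to M$, stationary in $t$ and $x$, with the following properties.
\begin{itemize}
\item[(i)] For every $t$, the law of $u(t,\cdot)$ is $\mu_\beta$.
\item[(ii)] For all $\chi$, $\zeta$, and $F$, we have $\|\cR_\eps(u;\zeta,F)\|_2\to0$ as $\eps\to0$. Moreover, $u$ is almost surely a weak solution of \eqref{SM}. In particular, $\mu_\beta$-almost every path is the initial datum of a global weak solution.
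\item[(iii)] For all $q<\infty$, we have $\|u(t,x)-u(t',x')\|_q\lesssim_q|t-t'|^{1/4}+|x-x'|^{1/2}$.
\item[(iv)] Let $\tilde u_\eps(t,x)=\eps^{-1/2}[u(\eps^2t,\eps x)-u(0,0)]$. As $\eps\to0$, the pair $(u(0,0),\tilde u_\eps)$ converges in law to $(p,e^{tJ_p\partial_x^2}B)$. Here, conditionally on $p$, the process $B$ is a two-sided Brownian motion in $T_pM$ with generator $\frac1{2\beta}\Delta$.
\end{itemize}
\end{theorem}

Part (iv) shows that the exponents in (iii) are optimal. We do not prove that the law of $u$ is unique, nor that $u$ is determined by $u(0,\cdot)$.

\section{The heat kernel spin chain}\label{S:chain}

Multiplying both the metric and $V$ by $\beta$ does not change \eqref{SM}, so we assume from now on that $\beta=1$. Let $2m$ be the real dimension of $M$ and $\iota:M\to\R^N$ the inclusion. Implicit constants never depend on the lattice spacing $h$ or the scale $\eps$.

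Let $K_s$ be the kernel of $e^{s\Delta_M/2}$, and define $E_s$ by
\[
\log K_s=-m\log(2\pi s)-s^{-1}\rho+E_s .
\]
We use two standard facts, for $0<s\le1$. First, near the diagonal $E_s(p,p')$ is smooth in all its variables up to $s=0$; see \cite[Theorem 1.1]{Lud}. The first two heat coefficients \cite[\S2.5]{BGV} give, with $v=\exp_p^{-1}p'$,
\begin{equation}\label{heat}
E_s(p,p')=\tfrac1{12}\Ric(v,v)+\tfrac s{12}\Scal(p)+O\bigl(|v|^3+s|v|+s^2\bigr).
\end{equation}
Second, on all of $M\times M$ one has \cite[\S5.5]{Hsu}
\begin{equation}\label{grad}
|\nabla\log K_s(p,p')|\lesssim s^{-1}d(p,p')+s^{-1/2}.
\end{equation}

Our spin chain has sites $x\in h\Z$ and equations of motion
\begin{equation}\label{chain}
\partial_tu(x)=\tfrac1hJ\nabla_{u(x)}\log\bigl[K_h(u(x-h),u(x))\,K_h(u(x),u(x+h))\bigr]-J\nabla U(u(x)).
\end{equation}
Let $\cL$ denote differentiation along this vector field \emph{with the last term omitted}. For a $C^1$ function $g$ of finitely many spins, let $|Dg|$ be the supremum of its derivatives in directions $(v_x)$ with $\sup_x|v_x|\le1$. Along \eqref{chain} we then have
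\begin{equation}\label{ddt}
\bigl|\tfrac{d}{dt}g-\cL g\bigr|\lesssim|Dg| .
\end{equation}

Time plays no further role until Section~\ref{S:inv}. Until then, $u:\R\to M$ is stationary Brownian motion and the spins are its values on $h\Z$. We realize $u$ as the projection of the solution to
\[
de=\textstyle\sum_iH_i(e)\circ dW^i
\]
in the unitary frame bundle. Here $H_i$ are the standard horizontal fields, $W$ is a two-sided Brownian motion in $\R^{2m}=\mathbb C^m$, and $e(0)$ is uniformly distributed and independent of $W$. The $H_i$ are divergence free, so the stochastic flow preserves volume \cite{Kunita}. Hence each $e(y)$ is uniform and independent of $W$. We set $\cF_y=\sigma(e(x):x\le y)$.

For a compact interval $I$, let $I^+$ be the interval between the nearest lattice points outside $I$ on either side. We write $x_I$ for the left endpoint of $I^+$, and $p_I=u(x_I)$.

\begin{lemma}\label{L:mart}
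If $g$ is a $C^1$ function of the spins in $I$, then $\cL g$ depends only on the spins in $I^+$, and $\E\{\cL g\,|\,\cF_{x_I}\}=0$.
\end{lemma}

\begin{proof}
Condition also on the spin at the right endpoint of $I^+$. The spins in $I$ then have density proportional to $\prod K_h$, the product being over the bonds in $I^+$. On these spins, $\cL$ is a multiple of the Hamiltonian vector field of $\log\prod K_h$. It preserves both this density and the volume.
\end{proof}

Next we derive the lattice form of \eqref{balance}. The field $X_F=-J\nabla F$ is divergence free, and
\[
\langle X_F,v\rangle=dF(Jv),\qquad \langle\nabla_vX_F,v\rangle=S_F(v,v),\qquad S_F(Jv,Jv)=-S_F(v,v).
\]
In particular, $S_F$ is traceless. Let $X^{(1)}$ and $X^{(2)}$ denote $X_F$ acting on the two factors of $M\times M$, and $\bX=X^{(1)}+X^{(2)}$. Define the current and the defect by
\[
j^s_F=\tfrac12(X^{(1)}-X^{(2)})\log K_s\qquad\text{and}\qquad b^s_F=s^{-1}\bX\log K_s .
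\]
As $\int K_s(p,p')\,dp'=1$ and $\operatorname{div}X_F=0$, both have mean zero under $K_s(p,p')\,dp'$. Thus, when evaluated at $(u(x),u(x+s))$, they have conditional mean zero given $\cF_x$.

For compactly supported $\psi:\R\to\R$, put
\begin{align*}
A_\psi(F)&=h\textstyle\sum_x\psi(x)F(u(x)),\\
B_\psi(F)&=\tfrac h2\textstyle\sum_x[\psi(x)+\psi(x+h)]\,b^h_F(u(x),u(x+h)),\\
C_\psi(F)&=\textstyle\sum_x[\psi(x)-\psi(x+h)]\,j^h_F(u(x),u(x+h)).
\end{align*}
Since $X^{(1)}\log K_h=j^h_F+\frac h2b^h_F$ and $X^{(2)}\log K_h=-j^h_F+\frac h2b^h_F$, we obtain
\begin{equation}\label{ABC}
\cL A_\psi=C_\psi+B_\psi .
\end{equation}

We will apply these functionals to random $F$, so we need bounds that hold for all $F$ at once. Fix an $L^2$-based Sobolev space $\cH\subset C^{10}(M)$, with norm $\|\cdot\|$. For $0<\eps\le1$ and $p\in M$, define two further Hilbert norms on $\cH$:
\begin{align*}
\|F\|_{\eps,p}^2&=\eps^{-2}|S_F(p)|^2+\eps^{-1}|\nabla S_F(p)|^2+\|F\|^2,\\
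[F]_{\eps,p}^2&=|\nabla F(p)|^2+\eps|\nabla^2F(p)|^2+\eps^2|\nabla^3F(p)|^2+\eps^3\|F\|^2 .
\end{align*}
If $\delta\le\eps$ and $\lambda=1+\eps^{-1/2}d(p,p')$, then Taylor's theorem gives
\begin{equation}\label{move}
\|F\|_{\delta,p'}\lesssim\tfrac\eps\delta\lambda^2\|F\|_{\eps,p}\qquad\text{and}\qquad[F]_{\eps,p'}\lesssim\lambda^3[F]_{\eps,p}.
\end{equation}
Martingale differences $\xi_n$ in a Hilbert space obey Burkholder's inequality \cite{Burk}:
\begin{equation}\label{burk}
\bigl\|\textstyle\sum_n\xi_n\bigr\|_q\le q\bigl(\sum_n\|\xi_n\|_q^2\bigr)^{1/2}\qquad\text{for }q\ge2 .
\end{equation}
We use this in $\cH^*$, conditionally on $\cF_{x_I}$, with the dual of a norm based at $p_I$.

\begin{lemma}\label{L:bond}
For $0<s\le1$ and $\lambda=1+s^{-1/2}d(p,p')$,
\begin{equation}\label{bond}
|b^s_F(p,p')|\lesssim\lambda^4\|F\|_{s,p},\qquad|j^s_F(p,p')|\lesssim\lambda s^{-1/2}\bigl(|\nabla F(p)|+|\nabla F(p')|\bigr).
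\end{equation}
Moreover, the functional
\begin{equation}\label{jIto}
F\mapsto s\,j^s_F(u(x),u(x+s))-\int_x^{x+s}\langle X_F(u),e\,dW\rangle
\end{equation}
has conditional mean zero given $\cF_x$, and its $L^q(\cH^*)$ norm is $\lesssim_qs$.
\end{lemma}

\begin{proof}
Write $d=d(p,p')$. Near the diagonal, the first variation formula gives
\begin{equation}\label{bform}
b^s_F=-s^{-2}\bX\rho+s^{-1}\bX E_s,\qquad\bX\rho=\int_0^1S_F(\dot\gamma,\dot\gamma),
\end{equation}
where $\gamma$ is the geodesic from $p$ to $p'$. Hence
\[
|\bX\rho|\lesssim d^2|S_F(p)|+d^3|\nabla S_F(p)|+d^4\|F\|.
\]
As $\bX$ is tangent to the diagonal, \eqref{heat} gives $|\bX E_s|\lesssim(d^2+s)\|F\|$. This proves the bound on $b^s_F$ for small $d$. When $d\gtrsim1$ it follows from \eqref{grad}, which also gives the bound on $j^s_F$.

In the same way, $s\,j^s_F=\langle X_F(p),\exp_p^{-1}p'\rangle+O((d^2+s)\|F\|)$. It\^o's formula then gives the bound on \eqref{jIto}. Both terms in \eqref{jIto} have conditional mean zero.
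\end{proof}

Let $I$ have length $\eps\in[4h,1]$. By a \emph{bump} on $I$ we mean a function $\psi$ supported in $I$ with Lipschitz constant at most $\eps^{-1}$. We write
\[
\omega_I=1+\eps^{-1/2}\sup_{x\in I^+}d(u(x),p_I)\qquad\text{and}\qquad\Gamma_\psi=\eps^{1/2}\sup_F\frac{|C_\psi(F)|}{[F]_{\eps,p_I}} .
\]
Below, $c$ denotes an absolute constant that may change from line to line.

\begin{lemma}\label{L:current}
For every bump and $q\ge2$, we have $\|\omega_I\|_q+\|\Gamma_\psi\|_q\lesssim q^c$. If $\psi\in C_c^\infty$ is fixed and $h\to0$, then in $L^q(\cH^*)$,
\begin{equation}\label{Clim}
C_\psi(F)\longrightarrow-\int\psi'\,\langle X_F(u),e\,dW\rangle=-\int\psi'\,dF(J\circ du).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\omega_I$ is the usual one for Brownian increments. The sum $C_\psi$ consists of $O(\eps/h)$ martingale differences. By \eqref{move} and \eqref{bond}, each has $L^q$ norm $\lesssim q^c(h/\eps)h^{-1/2}$ in the dual of $[\,\cdot\,]_{\eps,p_I}$. Now apply \eqref{burk}. The limit \eqref{Clim} follows from \eqref{jIto} and \eqref{burk}. The It\^o and Stratonovich integrals agree because $\operatorname{div}X_F=0$.
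\end{proof}

\section{A normal form on all scales}\label{S:NF}

For fixed $\psi$ and general $F$, the defect $B_\psi(F)$ has size $h^{-1/2}$. In this section we write it as the time derivative of a small quantity, plus a remainder that is bounded uniformly in $h$.

\begin{definition}
Let $\psi$ be a bump on an interval $I$ of length $\eps$. A \emph{corrector} for $\psi$ is a $C^1$ function $g_\psi$ of the spins in $I$, with values in $\cH^*$. Its \emph{remainder} is $r_\psi=B_\psi-\cL g_\psi$, so that
\begin{equation}\label{corrected}
\cL(A_\psi-g_\psi)=C_\psi+r_\psi .
\end{equation}
Its \emph{size} $\Lambda_\psi$ is the smallest random variable such that, for all $F\in\cH$,
\[
\eps^{-3}|g_\psi(F)|+\eps^{-5/2}|Dg_\psi(F)|+\eps^{-1}|r_\psi(F)|\le\Lambda_\psi\|F\|_{\eps,p_I}.
\]
\end{definition}

Throughout the paper, $\kappa=\frac1{10}$ and $q(\eps)=|\log\eps|^{22}$. The exponent $22$ is chosen so that $q(\eps^{1+\kappa})\ge8q(\eps)$.

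\begin{theorem}[Uniform correctors]\label{T:NF}
There is $\eps_0>0$, depending only on $M$, such that for $4h\le\eps\le\eps_0$, every bump on an interval of length $\eps$ has a corrector with $\|\Lambda_\psi\|_{q(\eps)}\le\eps^{-\kappa}$.
\end{theorem}

We begin with the geometric ingredient. Let $\pi$ denote the nearest-point projection onto $M$, defined in a tubular neighborhood.

\begin{lemma}\label{L:Pi}
There are bounded operators $\Pi_P$ on $\cH$, depending in a $C^1$ manner on $P\in\R^N$, with the following property. If $0<\eps\le1$, $\lambda\ge1$, $p,p'\in M$, and $|P-p|+|p'-p|\le\lambda\eps^{1/2}$, then
\begin{gather}
|\Pi_PF(p')|+\eps^{1/2}|\partial_P\Pi_PF(p')|+\eps^{1/2}[\Pi_PF]_{\eps,p'}\lesssim\lambda^4\eps^2\|F\|_{\eps,p},\label{Pi1}\\
\|F-\Pi_PF\|_{\eps,p}+\eps^{1/2}\|\partial_P\Pi_PF\|_{\eps,p}\lesssim\lambda^2\|F\|.\label{Pi2}
\end{gather}
For $P$ near $M$, we have $\Pi_P=\Pi_{\pi(P)}$. For smooth $F$, the function $\Pi_{p_1}F(p_2)$ is smooth on $M\times M$ and equals $-\frac12S_F(v,Jv)+O(|v|^3)$, where $v=\exp_{p_1}^{-1}p_2$.
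\end{lemma}

\begin{proof}
Let $v^a$ be complex linear coordinates on $T_{p_1}M$, and $F_{ab}$ the $(2,0)$ part of $\nabla^2F$. Then $S_F(v,v)=-2\operatorname{Im}(F_{ab}v^av^b)$. Since $\nabla J=0$, the tensors $S_F$ and $\nabla S_F$ carry the same information as $F_{ab}$ and $(\nabla_cF_{ab},\nabla_{\bar c}F_{ab})$, respectively. The curvature of a K\"ahler metric has type $(1,1)$, so $\nabla_cF_{ab}$ is symmetric in all three indices. Define
\[
\Pi_{p_1}F(\exp_{p_1}v)=\operatorname{Re}\bigl[F_{ab}v^av^b+\tfrac13\nabla_cF_{ab}\,v^av^bv^c+\nabla_{\bar c}F_{ab}\,v^av^b\bar v^c\bigr]
\]
for small $v$, with coefficients evaluated at $p_1$, and cut this off smoothly in $|v|$.

By the symmetry just noted, $\partial_{v^a}\partial_{v^b}$ of this polynomial is
\[
F_{ab}+\nabla_cF_{ab}\,v^c+\nabla_{\bar c}F_{ab}\,\bar v^c .
\]
In normal coordinates the Christoffel symbols are $O(|v|)$, as is the gradient of the polynomial, while $J$ is constant up to $O(|v|^2)$. Therefore $S_{\Pi_{p_1}F}$ and $S_F$ have the same value and first derivative at $p_1$. In other words,
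\begin{equation}\label{vanish}
(p_1,p_2)\mapsto S_{F-\Pi_{p_1}F}(p_2)\quad\text{vanishes to second order on the diagonal.}
\end{equation}
The $C^3$ norm of this tensor is $\lesssim\|F\|$.

Set $\Pi_P=\eta(P)\Pi_{\pi(P)}$, where $\eta$ is supported in the tubular neighborhood and equals one near $M$. If $\lambda\eps^{1/2}\gtrsim1$, both estimates follow from the boundedness of $\Pi_P$ and $\partial_P\Pi_P$. Otherwise $\eta\equiv1$ near $P$, and $p_1=\pi(P)$ is within $O(\lambda\eps^{1/2})$ of $p$ and $p'$. Then \eqref{Pi2} follows from \eqref{vanish}. For \eqref{Pi1}, we write
\[
\Pi_{p_1}F(p_2)=S_F(p_1)\cdot\Theta_2(p_1,p_2)+\nabla S_F(p_1)\cdot\Theta_3(p_1,p_2),
\]
where $\Theta_l$ is smooth and vanishes to order $l$ on the diagonal. It remains to use that $|\nabla^lS_F(p_1)|\lesssim(\lambda\eps^{1/2})^{2-l}\|F\|_{\eps,p}$ for $l=0,1,2$.
\end{proof}

The next lemma modifies a corrector so that its size multiplies only the weak norm $\|F\|$, up to factors in which it is damped by $\eps^{1/2}$. The base point $P$ is a local average of the spins. It must itself be corrected, since an uncorrected average has a velocity that diverges as $h\to0$.

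\begin{lemma}\label{L:step}
Let $\psi$ and $\tau$ be bumps on an interval $I$ of length $\eps$, with $A_\tau(1)\gtrsim\eps$. Given correctors for both, put $\Lambda=\Lambda_\psi+\Lambda_\tau$, $\lambda=\omega_I+\Gamma_\psi+\Gamma_\tau+\eps^{1/2}\Lambda$, and
\[
P=\frac{A_\tau(\iota)-g_\tau(\iota)}{A_\tau(1)},\qquad\tilde g_\psi(F)=A_\psi(\Pi_PF)+g_\psi(F-\Pi_PF).
\]
Then
\begin{equation}\label{Pbound}
\eps^{-1/2}|P-p_I|+\eps^{3/2}|\cL P|+|DP|\lesssim\lambda .
\end{equation}
Writing $\dot\Pi=\cL P\cdot\partial_P\Pi_P$, the remainder of the corrector $\tilde g_\psi$ is
\begin{equation}\label{rtilde}
\tilde r_\psi(F)=-C_\psi(\Pi_PF)-A_\psi(\dot\Pi F)+r_\psi(F-\Pi_PF)+g_\psi(\dot\Pi F),
\end{equation}
and
\begin{equation}\label{step}
\eps^{-3}|\tilde g_\psi(F)|+\eps^{-5/2}|D\tilde g_\psi(F)|+\eps^{-1}|\tilde r_\psi(F)|\lesssim\lambda^5\bigl(\|F\|_{\eps,p_I}+\Lambda\|F\|\bigr).
\end{equation}
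\end{lemma}

\begin{proof}
We have $\|\iota\|_{\eps,p_I}\lesssim\eps^{-1}$ and $[\iota]_{\eps,p_I}\lesssim1$. Using \eqref{corrected}, we find
\[
|P-p_I|\lesssim\eps^{1/2}\omega_I+\eps\Lambda,\quad|\cL P|\lesssim\eps^{-3/2}\Gamma_\tau+\eps^{-1}\Lambda,\quad|DP|\lesssim1+\eps^{1/2}\Lambda,
\]
which is \eqref{Pbound}. By the chain rule and \eqref{ABC},
\[
\cL\tilde g_\psi(F)=(C_\psi+B_\psi)(\Pi_PF)+(B_\psi-r_\psi)(F-\Pi_PF)+(A_\psi-g_\psi)(\dot\Pi F).
\]
Subtracting this from $B_\psi(F)$ gives \eqref{rtilde}. By Lemma~\ref{L:Pi} and \eqref{Pbound}, the four terms in \eqref{rtilde} are bounded by constant multiples of
\begin{equation}\label{four}
\eps\lambda^5\|F\|_{\eps,p_I},\qquad\eps\lambda^5\|F\|_{\eps,p_I},\qquad\eps\lambda^2\Lambda\|F\|,\qquad\eps\lambda^3\Lambda\|F\|,
\end{equation}
respectively. Likewise, $|\tilde g_\psi(F)|\lesssim\eps^3(\lambda^4\|F\|_{\eps,p_I}+\lambda^2\Lambda\|F\|)$. Finally, a derivative of $\tilde g_\psi(F)$ may fall on $A_\psi$, on $g_\psi$, or on $P$. These contributions are bounded by $\eps^{5/2}$ times
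\[
\lambda^4\|F\|_{\eps,p_I},\qquad\lambda^2\Lambda\|F\|,\qquad\text{and}\qquad\lambda^5\|F\|_{\eps,p_I}+\lambda^3\Lambda\|F\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:NF}]
Let $\psi$ be a bump on $I$, with $|I|=\eps$. Put $\delta=\eps^{1+\kappa}$ and $q=q(\eps)$. With $h$ fixed, we induct on the number of iterations of $\eps\mapsto\eps^{1+\kappa}$ needed to fall below $4h$.

If $\delta<4h$, we take $g_\psi=0$. Then $r_\psi=B_\psi$ is a sum of $O(\eps/h)$ martingale differences. By \eqref{move} and \eqref{bond}, each has $L^q$ norm $\lesssim q^c\eps$ in the dual of $\|\cdot\|_{\eps,p_I}$. Thus
\begin{equation}\label{base}
\|\Lambda_\psi\|_q\lesssim q^c(\eps/h)^{1/2}\lesssim q^c\eps^{-\kappa/2}.
\end{equation}

Suppose now that $\delta\ge4h$. Using a piecewise linear partition of unity, write $\psi=2\sum_n\psi_n$. Here the $\psi_n$ are $O(\eps/\delta)$ bumps on intervals $I_n\subset I$ of length $\delta$, with bounded overlap. Let $\tau_n$ be the largest bump on $I_n$, a tent function. The inductive hypothesis provides correctors for $\psi_n$ and $\tau_n$. We apply Lemma~\ref{L:step} to them, denote the quantities in that lemma by $\Lambda_n$ and $\lambda_n$, and define
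\[
g_\psi=2\textstyle\sum_n\tilde g_{\psi_n},\qquad\text{so that}\qquad r_\psi=2\sum_n\tilde r_{\psi_n}.
\]
This $g_\psi$ depends only on the spins in $I$. By \eqref{step} and \eqref{move},
\[
\delta^{-3}|\tilde g_{\psi_n}(F)|+\delta^{-5/2}|D\tilde g_{\psi_n}(F)|+\delta^{-1}|\tilde r_{\psi_n}(F)|\lesssim\Upsilon_n\|F\|_{\eps,p_I},
\]
where $\Upsilon_n=\lambda_n^5(\frac\eps\delta\omega_I^2+\Lambda_n)$. As $q(\delta)\ge8q$, we have $\|\Lambda_n\|_{8q}\le2\delta^{-\kappa}$. Lemma~\ref{L:current} then gives $\|\lambda_n\|_{8q}\lesssim q^c$. By H\"older's inequality,
\[
\|\Upsilon_n\|_q\lesssim q^c\bigl(\tfrac\eps\delta+\delta^{-\kappa}\bigr).
\]

We sum the $\tilde g_{\psi_n}$ and their derivatives by the triangle inequality. Their contribution to $\|\Lambda_\psi\|_q$ is $\lesssim(\delta/\eps)^{3/2}\max_n\|\Upsilon_n\|_q$.

For the remainders we use cancellation. By Lemma~\ref{L:mart}, $\tilde r_{\psi_n}=B_{\psi_n}-\cL\tilde g_{\psi_n}$ depends only on the spins in $I_n^+$ and has conditional mean zero given $\cF_{x_{I_n}}$. Split the indices into boundedly many families, in each of which the $I_n^+$ are disjoint. Each family is a sequence of martingale differences. By \eqref{burk}, the contribution of $r_\psi$ to $\|\Lambda_\psi\|_q$ is $\lesssim q(\delta/\eps)^{1/2}\max_n\|\Upsilon_n\|_q$. Altogether,
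\begin{equation}\label{ind}
\|\Lambda_\psi\|_q\lesssim q^c\bigl(\tfrac\delta\eps\bigr)^{1/2}\bigl(\tfrac\eps\delta+\delta^{-\kappa}\bigr)\lesssim q^c\eps^{-\kappa/2-\kappa^2}.
\end{equation}

The implicit constants in \eqref{base} and \eqref{ind} depend only on $M$. Since $q$ is a power of $|\log\eps|$ and $\frac\kappa2+\kappa^2<\kappa$, both bounds are at most $\eps^{-\kappa}$ when $\eps_0$ is small enough.
\end{proof}

\section{Identification of the nonlinearity}\label{S:id}

Fix $\chi$ as in the introduction, $F\in C^\infty(M)$, and $\phi\in C_c^\infty(\R)$. Let $I_0$ be a compact interval containing the support of $\phi$ in its interior. We abbreviate $X=X_F$ and $S=S_F$, and set
\[
\cZ_\eps(u)=\int\phi\,dF\bigl(J(\Delta_\eps u+\tfrac16\nabla\Scal(u))\bigr)\,dx .
\]

\begin{definition}
A family of random variables $Z$, indexed by $\eps$ and $h$, is \emph{negligible} if
\[
\lim_{\eps\to0}\ \limsup_{h\to0}\ \inf_g\ \bigl(\|g\|_2+\|Dg\|_2+\|Z-\cL g\|_2\bigr)=0,
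\]
where $g$ ranges over $C^1$ functions of the spins in $I_0$.
\end{definition}

Negligible families form a vector space. The goal of this section is the following.

\begin{theorem}\label{T:id}
The family $\cL A_\phi(F)-\cZ_\eps(u)$ is negligible.
\end{theorem}

For a random field $Z_y$ depending on $\eps$ and $h$, we write $Z_y=O(\eps^\alpha)$ if, for each $q<\infty$ and all sufficiently small $\eps$,
\[
\limsup_{h\to0}\ \sup_y\|Z_y\|_q\lesssim_q\eps^\alpha .
\]
We call the field \emph{centered} if there is a constant $c_0$ such that, for small $h$, $Z_y$ is $\cF_{y+c_0\eps}$-measurable and $\E\{Z_y\,|\,\cF_{y-c_0\eps}\}=0$. Its values at points more than $2c_0\eps$ apart are then orthogonal, and so
\begin{equation}\label{centered}
\Bigl\|\int\phi(y)Z_y\,dy\Bigr\|_2\lesssim\eps^{1/2}\sup_y\|Z_y\|_2 .
\end{equation}

We first express $\cZ_\eps$ through the centered field
\[
\cN_y=\int_0^\eps b^s_F\bigl(u(y-\tfrac s2),u(y+\tfrac s2)\bigr)\,s^2k_\eps''(s)\,ds .
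\]

\begin{lemma}\label{L:scal}
Up to an error with $L^2$ norm $\lesssim\eps^{1/2}$,
\[
\cZ_\eps(u)=-\int\phi'\,\langle X(u),e\,dW\rangle+\int\phi(y)\,\cN_y\,dy .
\]
\end{lemma}

\begin{proof}
The measure $s^2k''_\eps(s)\,ds$ on $(0,\eps)$ has mass one and bounded total variation. Pairing $s$ with $-s$, we see that $\int\phi\,dF(J\Delta_\eps u)\,dx$ is the integral against this measure of
\begin{multline*}
-s^{-2}\int(\phi_-X^{(1)}+\phi_+X^{(2)})\rho\,dy\\
=\int\frac{\phi_--\phi_+}s\,j^s_F+\frac{\phi_-+\phi_+}2\,b^s_F-\frac1s(\phi_-X^{(1)}+\phi_+X^{(2)})E_s\,dy .
\end{multline*}
Here $\phi_\pm=\phi(y\pm\frac s2)$, and functions on $M\times M$ are evaluated at $(u(y-\frac s2),u(y+\frac s2))$. We compute the three terms modulo errors with $L^2$ norm $\lesssim s^{1/2}$.

By \eqref{jIto}, and \eqref{centered} at scale $s$, the first term is $-\int\phi'\langle X,e\,dW\rangle$. As $\|b^s_F\|_2\lesssim s^{-1}$, the second is $\int\phi\,b^s_F\,dy$.

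In the third term, \eqref{grad} allows us to ignore the event that the two points are far apart. By \eqref{heat}, we may replace $\phi_\pm$ by $\phi$, and
\[
s^{-1}\bX E_s=\tfrac1{12s}(\Lie_X\Ric)(v,v)+\tfrac1{12}X\Scal+O\bigl(s^{-1}|v|^3+|v|+s\bigr)
\]
pointwise. By \eqref{centered}, the term $s^{-1}(\Lie_X\Ric)(v,v)$ may be replaced by its conditional mean given $\cF_{y-s/2}$, and hence by
\[
\operatorname{tr}\Lie_X\Ric=X\Scal+2\langle\Ric,S\rangle=X\Scal .
\]
The last equality holds because $\Ric$ is invariant under $J$, while $S$ is anti-invariant. Thus the third term is $-\frac16\int\phi\,X\Scal\,dy=-\frac16\int\phi\,dF(J\nabla\Scal)\,dy$.
\end{proof}

We now expand around a point $y$. Let
\[
w(s)=w_y(s)=\eps^{-1/2}\bigl(W(y+\eps s)-W(y)\bigr).
\]
This is a two-sided Brownian motion, independent of $e(y)$. For $a\in C_c^\infty(\R)$, let
\[
a_y(x)=\eps^{-1}a\bigl(\eps^{-1}(x-h\lfloor y/h\rfloor)\bigr).
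\]
The rounding ensures that integrals of lattice quantities over $y$ are finite sums; it has no effect as $h\to0$. The function $a_y$ is a constant times $\eps^{-1}$ times a bump on an interval of length comparable to $\eps$. We give it the same multiple of the corrector from Theorem~\ref{T:NF}. By Lemma~\ref{L:current} and \eqref{move}, the bounds
\begin{equation}\label{scaled}
\begin{gathered}
\eps^{-2}|g_{a_y}(G)|+\eps^{-3/2}|Dg_{a_y}(G)|+|r_{a_y}(G)|\le O(\eps^{-\kappa})\|G\|_{\eps,u(y)},\\
|C_{a_y}(G)|\le O(\eps^{-3/2})[G]_{\eps,u(y)}
\end{gathered}
\end{equation}
hold simultaneously for all $G\in\cH$.

Let $z:M\to\R^{2m}$ be the normal coordinates determined by the frame $e(y)$, smoothly cut off away from $u(y)$. The Christoffel symbols vanish at the origin. So, for bounded $s$, the matrices of $e(y+\eps s)$ and of $J$ at $u(y+\eps s)$ differ from their values at $s=0$ by $O(\eps)$. We apply It\^o's formula and \eqref{Clim}, forward for $s>0$ and backward for $s<0$. This gives
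\begin{align}
z(u(y+\eps s))&=\eps^{1/2}w(s)+O(\eps^{3/2}),\label{zexp}\\
C_{a_y}(Q\circ z)&=-\eps^{(l-4)/2}\int a'(s)\,dQ_{w(s)}\bigl(J\circ dw(s)\bigr)+O(\eps^{(l-2)/2})\label{Cexp}
\end{align}
for each fixed homogeneous polynomial $Q$ of degree $l\ge1$. Polynomials with random coefficients are handled by linearity, the coefficients being taken outside the stochastic integral.

\begin{lemma}\label{L:linear}
Let $\ell_a=\eps^{-1/2}(A_{a_y}-g_{a_y})(\iota)$ and $\bar\ell_a=\eps^{-1/2}\int a(s)u(y+\eps s)\,ds$. Extend $J_p$ by zero on the normal space at $p$. Then
\[
\ell_a=\bar\ell_a+O(\eps^{\frac12-\kappa}),\qquad|D\ell_a|=O(\eps^{-\frac12}),\qquad\eps^2\cL\ell_a=J_{u(y)}\bar\ell_{a''}+O(\eps^{\frac12-\kappa}).
\]
If $a=-\alpha'$ with $\alpha\in C_c^\infty$, then $\bar\ell_a=e(y)\int\alpha\,dw+O(\eps^{1/2})$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{zexp}. By \eqref{Clim},
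\[
\eps^{3/2}C_{a_y}(\iota)=-Je(y)\int a'\,dw+O(\eps^{1/2})=J_{u(y)}\bar\ell_{a''}+O(\eps^{1/2}).
\]
Now use \eqref{corrected} and \eqref{scaled}, together with $\|\iota\|_{\eps,u(y)}\lesssim\eps^{-1}$.
\end{proof}

Apply Lemma~\ref{L:step} with both $\psi$ and $\tau$ proportional to $\chi_y$. We write $P_y$ for the resulting base point, and $R_y=\tilde r_{\chi_y}(F)$. Thus
\begin{equation}\label{BR}
B_{\chi_y}(F)=\cL\tilde g_{\chi_y}(F)+R_y,\qquad|\tilde g_{\chi_y}(F)|+|D\tilde g_{\chi_y}(F)|=O(\eps^{1/2}),
\end{equation}
and $R_y$ is centered by Lemma~\ref{L:mart}. Both $R_y$ and $\cN_y$ are $O(\eps^{-1})$. In view of \eqref{centered}, we must compare them at orders $\eps^{-1}$ and $\eps^{-1/2}$.

For $f\in L^2(\R^l)$, let $\bI_l(f)=\int f\,dw^{\otimes l}$ be the tensor-valued multiple Wiener--It\^o integral. Given a smooth covariant $l$-tensor field $T$ on $M$, we write $T\cdot\bI_l(f)$ for its contraction with the components of $T$ in the frame $e(y)$.

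\begin{definition}
A \emph{cubic field} $\cC_y$ is a finite sum of terms $T\cdot\bI_3(f)$ and $T\cdot\bI_1(f)$. The tensors and kernels are independent of $\eps$, the kernels are compactly supported, and $\int f=0$ in each term of the second kind.
\end{definition}

\begin{lemma}\label{L:expand}
There are a cubic field $\cC_y$ and a field $Y_y=O(1)$, continuously differentiable in $y$ as a map into $L^2$, such that $Y_y$ and $\partial_yY_y$ are centered and
\[
R_y-\cN_y=\partial_yY_y+\eps^{-1/2}\cC_y+O(\eps^{-\kappa}).
\]
\end{lemma}

\begin{proof}
We may assume that $P=P_y$ and the relevant piece of the path lie in a small fixed neighborhood of $u(y)$. Indeed, the complementary event has probability smaller than any power of $\eps$, and all our quantities are $O(\eps^{-c})$. Note also that $A_{\chi_y}(1)\to1$ as $h\to0$.

\textbf{Step 1.} Let $\bar p=\pi(P)$, $\bar z=z(\bar p)$, $\dot z=d(z\circ\pi)_P(\cL P)$, and $\bar w=\int\chi w\,ds$. We claim that
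\begin{equation}\label{zbar}
\bar z=\eps^{1/2}\bar w+O(\eps^{\frac32-\kappa})\qquad\text{and}\qquad\dot z=\eps^{-3/2}J\int\chi''w\,ds+O(\eps^{-\frac12-\kappa}).
\end{equation}
By \eqref{scaled} and \eqref{zexp}, $P=u(y)+\eps^{1/2}e(y)\bar w+O(\eps^{1-\kappa})$. Hence $P-\bar p=O(\eps^{1-\kappa})$.

Consider $G=d(z\circ\pi)_P\circ\iota:M\to\R^{2m}$. The map $d\pi_P$ annihilates the normal space at $\bar p$, and the Hessian of $\iota$ is normal. Therefore $\nabla^2G(\bar p)=0$. At $\bar p$ we also have $dG-dz=O(\eps^{1-\kappa})$ and $\nabla^2z=O(\eps^{1/2})$. By \eqref{move},
\[
\|G\|_{\eps,u(y)}=O(\eps^{-1/2})\qquad\text{and}\qquad[G-z]_{\eps,u(y)}=O(\eps^{1-\kappa}).
\]
In particular, $G-G(\bar p)=z-\bar z+O(\eps^{3/2-\kappa})$ along the path. Since $P-\bar p$ is normal,
\[
A_{\chi_y}\bigl(G-G(\bar p)\bigr)=g_{\chi_y}(G)=O(\eps^{\frac32-\kappa}).
\]
With \eqref{zexp}, this proves the first part of \eqref{zbar}. For the second, \eqref{corrected} and \eqref{scaled} give
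\[
A_{\chi_y}(1)\,\dot z=(C_{\chi_y}+r_{\chi_y})(G)=C_{\chi_y}(z)+O(\eps^{-\frac12-\kappa}),
\]
and we apply \eqref{Cexp}.

\textbf{Step 2.} By \eqref{four}, the last two terms in \eqref{rtilde} contribute $O(\eps^{-\kappa})$ to $R_y$. In the first two, we Taylor expand in $z_1=z(p_1)$ and $z_2=z(p_2)$:
\[
\Pi_{p_1}F(p_2)=-\tfrac12S\bigl(z_2-z_1,J(z_2-z_1)\bigr)+Q_3(z_1,z_2)+Q_4(p_1,p_2).
\]
Here $S$ is evaluated at $u(y)$, and $Q_3$ is a homogeneous cubic whose coefficients are smooth tensor fields evaluated there. The remainder $Q_4$ is smooth and vanishes to fourth order at $(u(y),u(y))$. Both $[Q_4(\bar p,\cdot)]_{\eps,u(y)}$ and the values of $\partial_1Q_4(\bar p,\cdot)$ along the path are $O(\eps^{3/2})$, so $Q_4$ contributes $O(1)$. By \eqref{zexp}, \eqref{Cexp}, and \eqref{zbar},
\[
R_y=\eps^{-1}R^{(2)}+\eps^{-1/2}R^{(3)}+O(\eps^{-\kappa}),
\]
where
\begin{align*}
R^{(2)}&=\int\chi'\,S(w-\bar w,\circ\,dw)=-\tfrac12\int\chi''\,S(w-\bar w,w-\bar w)\,ds,\\
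R^{(3)}&=\int\chi'\,\partial_2Q_3(\bar w,w)\,J\circ dw-\Bigl(\int\chi\,\partial_1Q_3(\bar w,w)\,ds\Bigr)J\int\chi''w\,ds .
\end{align*}
The term $A_{\chi_y}(\dot\Pi F)$ does not contribute to $R^{(2)}$, because $\int\chi\,(w-\bar w)\,ds=0$.

Similarly, we use \eqref{bform} and expand the symmetric function $\bX\rho$ to third order. This gives $\cN_y=\eps^{-1}\cN^{(2)}+\eps^{-1/2}\cN^{(3)}+O(1)$, where
\[
\cN^{(2)}=-\int_0^1k''(s)\,S\bigl(w(\tfrac s2)-w(-\tfrac s2),w(\tfrac s2)-w(-\tfrac s2)\bigr)\,ds
\]
and $\cN^{(3)}$ is the integral against $k''$ of a cubic that is symmetric in $w(\frac s2)$ and $w(-\frac s2)$.

By the product formula for Wiener integrals, $R^{(3)}-\cN^{(3)}$ is a finite sum of terms $T\cdot\bI_3(f)$ and $T\cdot\bI_1(f)$. Since $\chi$ is even, it is invariant under $w(s)\mapsto w(-s)$. This reflection sends $\bI_1(f)$ to $-\bI_1(f(-\,\cdot))$, so each first-order kernel may be replaced by its odd part. Thus $R^{(3)}-\cN^{(3)}$ is a cubic field.

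\textbf{Step 3.} As $S$ is traceless, $R^{(2)}-\cN^{(2)}=S\cdot\bI_2(f)$. The kernel $f$, read off from the formulas above, is bounded, symmetric, even, and supported in $[-\frac12,\frac12]^2$. Moreover,
\begin{align*}
\xi^2\hat f(\xi,-\xi)&=-\tfrac12\int\chi''(s)\,|e^{i\xi s}-\hat\chi(\xi)|^2\,ds+\int_0^\infty k''(s)\,(2-2\cos\xi s)\,ds\\
&=-\xi^2\hat\chi(\xi)^2+\xi^2\hat k(\xi)=0 .
\end{align*}
Hence $f$ has integral zero along almost every line parallel to the diagonal. It follows that $f_1(\sigma,\sigma')=\int_0^\infty f(\sigma+s,\sigma'+s)\,ds$ is supported in the same square. By construction, $\eps\partial_y\bI_2(f_1)=\bI_2(f)$.

Let $S(e)$ denote the matrix of $S$ in the frame $e$, and define
\[
Y_y=\bar S_y\cdot\bI_2(f_1),\qquad\text{where}\qquad\bar S_y=\int\chi(s+1)\,S(e(y+\eps s))\,ds .
\]
Both $\bar S_y$ and $\partial_y\bar S_y$ are $\cF_{y-\eps/2}$-measurable, so $Y_y$ and $\partial_yY_y$ are centered. Using $S(e(y+\eps s))=S(e(y))+\eps^{1/2}\nabla_{w(s)}S+O(\eps)$, we find
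\[
\eps^{-1}S\cdot\bI_2(f)-\partial_yY_y=\eps^{-1/2}\bigl[\nabla_{v_1}S\cdot\bI_2(f)+\nabla_{v_2}S\cdot\bI_2(f_1)\bigr]+O(1),
\]
where $v_1=-\int\chi(s+1)w(s)\,ds$ and $v_2=\int\chi'(s+1)w(s)\,ds$.

It remains to see that the bracket is a cubic field. The vector $v_2$ involves only increments of $w$ to the left of $-\frac12$, so the second product lies in the third chaos. The vector $v_1$ is a Wiener integral whose kernel equals $1$ on $[-\frac12,0]$ and $0$ on $(0,\infty)$. The first-order kernel of the first product is therefore a multiple of $\int_{\sigma<0}f(\sigma,\cdot)\,d\sigma$. As $f$ is even, the integral of this function is $\frac12\iint f=0$.
\end{proof}

The term $\eps^{-1/2}\int\phi\,\cC_y\,dy$ need not be small at a fixed time. It is removed by one more normal form, which is possible because three-wave resonances form a null set.

\begin{lemma}\label{L:cubic}
Suppose $Z_y$ is centered and $Z_y=\eps^{-1/2}\cC_y+O(\eps^{-\kappa})$ for a cubic field $\cC_y$. Then $\int\phi(y)Z_y\,dy$ is negligible.
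\end{lemma}

\begin{proof}
We allow complex tensors and kernels, and take real parts at the end. Let $T_n\cdot\bI_3(f_n)$ be the third-order terms of $\cC$, and $\Sigma$ the plane $\xi_1+\xi_2+\xi_3=0$. We first show that
\begin{equation}\label{var}
\limsup_{\eps\to0}\ \limsup_{h\to0}\Bigl\|\int\phi Z_y\,dy\Bigr\|_2\lesssim\|\phi\|_{L^2}\sum_n\|T_n\|_{L^\infty}\|\hat f_n\|_{L^2(\Sigma)},
\end{equation}
with a constant depending only on $m$.

Write $\cC_y=\cC(e(y),w_y)$. When the square of the norm is expanded, only pairs $y'=y+\eps s$ with $s$ bounded contribute. For these, $e(y')=e(y)+O(\eps^{1/2})$ and $w_{y'}=w_y(s+\cdot)-w_y(s)$. The square therefore converges to
\[
\|\phi\|_{L^2}^2\int_\R\E\Bigl\{\cC(e,w)\,\overline{\cC\bigl(e,w(s+\cdot)-w(s)\bigr)}\Bigr\}\,ds,
\]
where $e$ and $w$ are independent. The integral is a nonnegative quadratic form in $\cC$. By the Wiener isometry and Plancherel, it is $\lesssim\|T\|_{L^\infty}^2\|\hat f\|^2_{L^2(\Sigma)}$ for $T\cdot\bI_3(f)$. For $T\cdot\bI_1(f)$ it is a multiple of $|\int f|^2=0$. This proves \eqref{var}.

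We may decompose each $T_n$ into tensors $T$ of pure type. This means that there are signs $\nu_l=\pm1$ such that applying $J$ to the $l$th argument multiplies $T$ by $i\nu_l$. Extend such a $T$ to a smooth compactly supported tensor field on $\R^N$. Given $\alpha_1,\alpha_2,\alpha_3\in C_c^\infty(\R)$, let
\[
\Xi_y=\eps^{3/2}\,T_{P_y}\bigl(\ell_{-\alpha_1'},\ell_{-\alpha_2'},\ell_{-\alpha_3'}\bigr).
\]
By \eqref{Pbound} and Lemma~\ref{L:linear}, we have $|\Xi_y|+|D\Xi_y|=O(\eps)$ and
\[
\cL\Xi_y=i\eps^{-1/2}\bigl[\nu_1T\bigl(\bI_1(\alpha_1''),\bI_1(\alpha_2),\bI_1(\alpha_3)\bigr)+\cdots\bigr]+O(\eps^{-\kappa}),
\]
where the dots stand for the two analogous terms. The field $\cL\Xi_y$ is centered, by Lemma~\ref{L:mart}.

The bracket is a cubic field. Indeed, consider the contraction of the first two arguments. The corresponding trace of $T$ vanishes unless $\nu_1=-\nu_2$. In that case the first two terms cancel, because $\int\alpha_1''\alpha_2=\int\alpha_1\alpha_2''$. The third term leaves a multiple of the kernel $\alpha_3''$, which has integral zero. The other two contractions are treated in the same way.

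The third-order kernel of the bracket has Fourier transform
\[
-\Omega(\xi)\,\hat\alpha_1(\xi_1)\hat\alpha_2(\xi_2)\hat\alpha_3(\xi_3),\qquad\text{where}\quad\Omega(\xi)=\nu_1\xi_1^2+\nu_2\xi_2^2+\nu_3\xi_3^2 .
\]
For every choice of signs, $\Omega\ne0$ almost everywhere on $\Sigma$. The products $\hat\alpha_1\hat\alpha_2\hat\alpha_3$ span a dense subspace of the Schwartz space of $\R^3$. Hence these Fourier transforms span a dense subspace of $L^2(\Sigma)$.

Consequently, by subtracting from $Z_y$ a finite linear combination of fields $\cL\Xi_y$, we can make the right side of \eqref{var} as small as we wish. In the definition of negligibility, we take $g$ to be the same combination of the functions $\int\phi\,\Xi_y\,dy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:id}]
Let $\phi^\eps=\int\phi(y)\chi_y\,dy$. Taking $g=A_{\phi-\phi^\eps}(F)$ shows that $\cL A_{\phi-\phi^\eps}(F)$ is negligible. By \eqref{ABC}, \eqref{Clim}, and \eqref{BR}, the family $\cL A_{\phi^\eps}(F)$ differs by a negligible one from
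\[
-\int\phi'\,\langle X(u),e\,dW\rangle+\int\phi(y)R_y\,dy .
\]
By Lemma~\ref{L:scal}, it remains to consider
\[
\int\phi\,(R_y-\cN_y)\,dy=\int\phi\,(R_y-\cN_y-\partial_yY_y)\,dy-\int\phi'\,Y_y\,dy .
\]
The first term on the right is negligible by Lemmas~\ref{L:expand} and~\ref{L:cubic}. The second tends to zero in $L^2$ by \eqref{centered}.
\end{proof}

\section{Invariance of the Gibbs measure for Schr\"odinger maps}\label{S:inv}

Consider \eqref{chain} on the finite lattice $h\Z/L\Z$, with $L/h$ an integer and $U=V+\frac16\Scal$. This is a smooth Hamiltonian system on a compact manifold. Its flow is global and preserves the probability measure
\[
d\mu^{h,L}\ \propto\ \prod_xK_h\bigl(u(x),u(x+h)\bigr)\,e^{-hU(u(x))}\,d\mathrm{vol}(u(x)).
\]
Let $u^h(t,x)\in\R^N$ be the corresponding stationary solution, interpolated linearly in $x$.

The measure $\mu^{h,L}$ is a sampled Brownian loop measure, weighted by a Riemann sum. For fixed $L$, the law of $u^h(0,\cdot)$ therefore converges to the Gibbs measure on the circle as $h\to0$. When $\X$ is a circle, we keep $L$ fixed. When $\X=\R$, we choose a diagonal sequence $L\to\infty$, $h\to0$ along which this law converges to $\mu_1$, for the topology of locally uniform convergence.

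The next lemma transfers the estimates of the previous sections to the chain.

\begin{lemma}\label{L:dom}
Let $I$ be an arc of length at most $c_1$, whose complement has length at least $c_2>0$. For small $h$, the law under $\mu^{h,L}$ of the spins in $I$ has a density with respect to sampled stationary Brownian motion that is bounded in terms of $c_1$, $c_2$, $M$, and $U$.
\end{lemma}

\begin{proof}
Up to normalization, the density is $\exp\{-h\sum_IU\}$ times a function of the two end spins, obtained by integrating out the complementary arc. Single out a piece of length about $c_2/3$ at each end of that arc. The transfer kernel of each piece is comparable to $K_{c_2/3}$, and so to a constant. The ratio of the supremum to the infimum of the density is therefore bounded.
\end{proof}

\begin{proposition}\label{P:tight}
For each $q<\infty$, uniformly in $h$ and in $L\gtrsim1$,
\[
\|u^h(t,x)-u^h(t',x')\|_q\lesssim_q|t-t'|^{1/4}+|x-x'|^{1/2}.
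\]
\end{proposition}

\begin{proof}
As $M$ is bounded, only small increments matter. Those in $x$ are controlled by Lemma~\ref{L:dom}. For those in $t$, we may assume that $x$ is a lattice point. Put $\eps=|t-t'|^{1/2}$.

If $\eps<4h$, we use that $\|\partial_tu^h(t,x)\|_q\lesssim h^{-3/2}$, by \eqref{grad}. Otherwise, let $P$ be the base point from Lemma~\ref{L:step} for the tent function on an interval of length $\eps$ containing $x$, with the corrector from Theorem~\ref{T:NF}. By \eqref{ddt}, \eqref{Pbound}, Lemma~\ref{L:dom}, and stationarity,
\[
\|P(t)-u^h(t,x)\|_q\lesssim_q\eps^{1/2}\qquad\text{and}\qquad\|\partial_tP(t)\|_q\lesssim_q\eps^{-3/2}
\]
at all times. The increment is thus $\lesssim_q\eps^{1/2}+|t-t'|\eps^{-3/2}=2|t-t'|^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:tight} and Kolmogorov's criterion, the laws of $u^h$ are tight for locally uniform convergence. Let $u$ be any subsequential limit in law. It takes values in $M$ and is stationary in $t$. It is also stationary in $x$, because $u^h$ is stationary under $h\Z$. Properties (i) and (iii) pass to the limit.

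We turn to (ii). Extend the smooth functions appearing in $\cR_\eps$ and $\cZ_\eps$ to the ambient Euclidean space, with compact support. For fixed $\eps$, these functionals are then bounded and Lipschitz for the uniform norm on a compact set.

Suppose first that $\zeta=\theta(t)\phi(x)$, with $\phi$ supported in a short interval. Along \eqref{chain},
\[
\tfrac d{dt}A_\phi(F)=\cL A_\phi(F)-A_\phi\bigl(dF(J\nabla U)\bigr).
\]
Recall that $U=V+\frac16\Scal$. Up to Riemann sum errors that vanish as $h\to0$, we therefore have
\[
\cR_\eps(u^h;\zeta,F)=\int\theta(t)\bigl[\cZ_\eps(u^h)-\cL A_\phi(F)\bigr]\,dt .
\]
Under Wiener measure, replacing a path by its interpolation changes $\cZ_\eps$ by a quantity that tends to zero in $L^2$ as $h\to0$. By Theorem~\ref{T:id}, \eqref{ddt}, and Lemma~\ref{L:dom}, we may thus write
\[
\cZ_\eps(u^h)-\cL A_\phi(F)=\tfrac d{dt}g+r,
\]
where $g$ and $r$ are functions of the spins whose $L^2(\mu^{h,L})$ norms tend to zero as $h\to0$ and then $\eps\to0$. Integrating by parts in $t$ and using stationarity, we obtain
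\[
\|\cR_\eps(u;\zeta,F)\|_2=\lim_{h\to0}\|\cR_\eps(u^h;\zeta,F)\|_2\le\limsup_{h\to0}\bigl(\|\theta'\|_{L^1}\|g\|_2+\|\theta\|_{L^1}\|r\|_2\bigr).
\]
The right side tends to zero as $\eps\to0$.

To treat general $\zeta$, fix any sequence $\eps_n\to0$ and a small rectangle in spacetime. The maps $(\theta,\phi,F)\mapsto\cR_{\eps_n}(u;\theta\phi,F)$, with $\theta\phi$ supported in a slightly larger rectangle, are continuous trilinear maps from Fr\'echet spaces into $L^2$. They converge pointwise to zero. By the uniform boundedness principle, they are bounded by a product of $C^l$ norms, uniformly in $n$. Now expand $\zeta$ as a Fourier series times a product cutoff, and $F$ in eigenfunctions of $\Delta_M$. For $l'$ large, dominated convergence over the modes gives
\[
\Bigl\|\sup\bigl\{|\cR_{\eps_n}(u;\zeta,F)|:\|\zeta\|_{C^{l'}}\le1,\ \|F\|_{C^{l'}}\le1\bigr\}\Bigr\|_2\longrightarrow0,
\]
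where $\zeta$ is supported in the given rectangle.

A partition of unity now yields the first claim in (ii). Along a subsequence, the suprema tend to zero almost surely for each rectangle in a countable cover. Hence $u$ is almost surely a weak solution. Its law is carried by a $\sigma$-compact set of weak solutions. The initial data of these solutions form a $\sigma$-compact set, which has full measure by (i).

Finally, we prove (iv). The fields $\tilde u_\eps$ obey the bounds in (iii) uniformly in $\eps$, so they are tight. Let $(p,\tilde u)$ be a limit point of $(u(0,0),\tilde u_\eps)$. Then $\tilde u$ takes values in $T_pM$, and $\tilde u(0,\cdot)$ is a two-sided Brownian motion there, by (i).

Take $y=0$ in Lemma~\ref{L:linear} and integrate along the chain, using \eqref{ddt}, Lemma~\ref{L:dom}, and stationarity. Letting $h\to0$, we get
\[
\Bigl\|\int a\,[\tilde u_\eps(t)-\tilde u_\eps(0)]\,dx-\int_0^tJ_{u(\eps^2t',0)}\int a''\,\tilde u_\eps(t')\,dx\,dt'\Bigr\|_2\lesssim_{a,t}\eps^{\frac12-\kappa}
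\]
for every $a\in C_c^\infty(\R)$. Thus $\partial_t\tilde u=J_p\partial_x^2\tilde u$ in the sense of distributions. By the moment bounds and Borel--Cantelli, $\tilde u$ almost surely grows at most polynomially in $x$, locally uniformly in $t$. The free Schr\"odinger equation has a unique solution in $C(\R;\mathcal S')$ with given data, so $\tilde u(t)=e^{tJ_p\partial_x^2}\tilde u(0)$. This identifies the limit.
\end{proof}

\begin{remark}
If $X_F$ is a Killing field, then $b^s_F=0$ and $X_F\Scal=0$. Lemma~\ref{L:scal} then identifies the limit of $dF(J\Delta_\eps u)$ at each fixed time. For $M=\mathbb S^2$, $Jv=-u\times v$, and $V=0$, our solutions therefore satisfy the Heisenberg model of \cite{AKV} in conservation form,
\[
\partial_tu=-\partial_x(u\times\partial_xu),
\]
with the current understood as a Stratonovich integral in $x$.
\end{remark}

\end{document}
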